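\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=145mm,textheight=230mm,centering]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\title[Interior points of typical self-affine sets]{Interior points of typical self-affine sets at the sharp volume threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom
\begin{abstract}
Let $T_1,\dots,T_m$ be invertible $d\times d$ matrices of norm less than $1/2$. If $\sum_i|\det T_i|>1$, the attractor of the maps $x\mapsto T_ix+a_i$ has positive Lebesgue measure for almost all translations $a_i$. Feng and Feng conjectured that it then has non-empty interior as well. We prove this conjecture in every dimension, with no commutativity, irreducibility or bunching assumption. More precisely, interior points exist for an open set of translations of full measure, and they survive small perturbations of the maps. The Sobolev method of projection theory does not reach this threshold. We replace it by a multilinear estimate, which rests on a rigidity property of the overlaps: they involve many linearly independent combinations of the translations.
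\end{abstract}
\maketitle

\section{Introduction}
Almost every orthogonal projection of a Borel set onto a $d$-plane has positive measure if the dimension of the set exceeds $d$, and has interior points if the dimension exceeds $2d$; see \cite{Mattila2015,PeresSchlag2000}. The second statement comes from applying the Sobolev embedding to the projections of a Frostman measure. For general measures in the plane, this embedding is all that can be said about integrability. Orponen \cite{Orponen2025} proved that the exponent $2/(2-s)$ which it gives for $s$-Frostman measures cannot be increased, and Vergara \cite{Vergara2026} showed that even weak integrability at that exponent can fail in every direction. These examples arrange the mass differently in different places and at different scales. It is natural to ask whether the gap between positive measure and interior closes when the arrangement is generated by finitely many maps. We show that it does in the standard model for that situation.

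Let $T_1,\dots,T_m$ be invertible real $d\times d$ matrices with $\|T_i\|<1/2$. For $a=(a_1,\dots,a_m)\in\R^{md}$, put $f_i(x)=T_ix+a_i$, and let $K^a$ be the non-empty compact set satisfying $K^a=\bigcup_if_i(K^a)$. For a word $w=w_1\dots w_n$, write $f_w=f_{w_1}\circ\dots\circ f_{w_n}$ and $T_w=T_{w_1}\cdots T_{w_n}$. The sets $K^a$ are linear images of one compact set, by \eqref{eq:U} below. When $d=1$ they are, up to scaling, the orthogonal projections onto lines of a Cantor set in $\R^m$. The relevant quantity is
\[
 Z=\sum_{i=1}^m|\det T_i|.
\]
If $Z<1$, then $|K^a|\le Z|K^a|$ forces $|K^a|=0$ for all $a$. Falconer \cite{Falconer1988} and Solomyak \cite{Solomyak1998} determined the dimension of $K^a$ for almost every $a$, and Jordan, Pollicott and Simon \cite{JPS2007} proved that $|K^a|>0$ for almost every $a$ when $Z>1$.

Feng and Feng \cite{FengFeng} studied the existence of interior points. They obtained them for almost every $a$ if $\sum_{|w|=n}\|T_w^{-1}\|^{-d}|\det T_w|>1$ for some $n$, and also if the matrices commute and $\sum_i|\det T_i|^2>1$. For similarities, both conditions say that the similarity dimension exceeds $2d$, whereas $Z>1$ says that it exceeds $d$. They conjectured in \cite[Section~1]{FengFeng} that $Z>1$ is always sufficient. We confirm this.

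\begin{theorem}\label{thm:main}
Let $d\ge1$, and let $T_1,\dots,T_m$ be invertible real $d\times d$ matrices with
\[
 \max_i\|T_i\|<\tfrac12,\qquad\sum_{i=1}^m|\det T_i|>1.
\]
There is an open set $\mathcal O\subset\R^{md}$ of full Lebesgue measure such that $K^a$ has non-empty interior for every $a\in\mathcal O$. More precisely, for every $a\in\mathcal O$ there are a non-empty compact set $C\subset\R^d$ and a finite set $\cW$ of non-empty words such that
\begin{equation}\label{eq:cover}
 C\subset\bigcup_{w\in\cW}f_w(\operatorname{int}C).
\end{equation}
\end{theorem}

Iterating \eqref{eq:cover} gives $C\subset K^a$. By compactness, \eqref{eq:cover} persists under small changes of the translations and of the matrices. Hence, among all systems of $m$ invertible affine maps of norm less than $1/2$, an open dense set of full measure satisfies a dichotomy: the attractor either is Lebesgue null or has interior points. Some exceptions must be allowed in such statements, since there are planar self-similar sets of positive measure and empty interior \cite{CJPPS2006}. We make no assertion about $Z=1$, or about boundedness of the densities of self-affine measures.

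Several related results concern conformal systems. Moreira and Yoccoz \cite{MoreiraYoccoz2001} produced intervals in sums of generic non-linear Cantor sets, and \eqref{eq:cover} is a form of their recurrent compact set criterion. Takahashi \cite{Takahashi} adapted their method to self-similar sets on the line, using perturbations with many degrees of freedom. In Theorem~\ref{thm:main} only the $m$ given translations may vary. Shmerkin \cite{Shmerkin2019} obtained densities in every $L^q$, $q<\infty$, for typical Bernoulli convolutions. For self-similar measures with rich rotation groups, absolute continuity and smoothness of prescribed projections are studied in \cite{ARW2026,JinSahlsten2026}.

\subsection*{Idea of the proof}
A point belongs to $K^a$ if it has a bounded orbit under the inverse maps. We run a random walk along such orbits. It can be continued except on a set of exponentially small measure, and we must prevent it from being trapped in that set. Suppose that $B$ is a set of unfavourable points determined by words of length $t$, and that these words satisfy $\|T_w^{-1}\|\le2^{\beta t}$. Then $B$ hardly changes when $a$ moves by less than $2^{-\beta t}$. Such a movement suffices to displace the copies $f_w(B)$, $|w|\ge\beta t$, by their full diameters. If $k$ of these copies move independently, the density of their intersection is about $|B|^k$. We have multiplied the length by $1+\beta$ and the logarithm of the measure by $k$. If $k>1+\beta$, repetition makes the unfavourable set too small to be non-empty. Intersecting random translates in this way goes back to Erd\H{o}s and R\'enyi \cite{ErdosRenyi1965}.

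Transversality supplies only $k=2$, while $\beta$ can be arbitrarily large. However, $Z>1$ implies that $\beta$ can be taken below $\log_2m-d+1$, so strong anisotropy comes with many parameters. The difficulty is that the $k$ copies must overlap, and when $Z$ is near $1$ there may be just one overlapping pair of first-level pieces. Section~\ref{sec:ind} shows that enough independent overlaps nevertheless occur at deeper levels. Otherwise the attractor would carry a non-constant invariant field of subspaces, or would map equivariantly onto a measure whose dimension is too large for its entropy. Both alternatives contradict the mixing properties of Section~\ref{sec:mix}.

Throughout, the matrices are fixed and logarithms are to base $2$. We write $X\lesssim Y$ for $X\le CY$, where $C$ does not depend on the word length $n$ or on the scale; other dependencies are specified when they matter. We denote the cylinder of a word $w$ by $[w]$, the prefix of length $n$ of $\omega$ by $\omega|n$, and the longest common prefix by $\omega\wedge\omega'$. An \emph{antichain} is a finite set of finite words, none of which is a prefix of another. The dependence on $a$ is usually suppressed.

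\section{A mixing lemma for typical translations}\label{sec:mix}
Put $\theta=\max_i\|T_i\|$, $p_i=|\det T_i|/Z$ and $p_w=p_{w_1}\cdots p_{w_n}$. Let $\mu$ be the Bernoulli measure with weights $p_i$ on $\Sigma=\{1,\dots,m\}^{\mathbb N}$, and set
\[
 h=-\sum_ip_i\log p_i,\qquad H=\lceil h\rceil.
\]
Since $|\det T_i|<2^{-d}$ and $h\le\log m$, we have
\begin{equation}\label{eq:count}
 h>d+\log Z,\qquad H\ge d+1,\qquad m\ge2^{H-1}+1\ge2H-1.
\end{equation}
For a finite or infinite word $\omega$, define a linear map $U(\omega)\colon\R^{md}\to\R^d$ by
\begin{equation}\label{eq:U}
 U(\omega)a=\sum_{n\ge1}T_{\omega|(n-1)}a_{\omega_n}.
\end{equation}
Then $\|U(\omega)\|\le2$, $U(w\omega)=U(w)+T_wU(\omega)$ and $f_w(x)=T_wx+U(w)a$. The coding map is $\pi(\omega)=U(\omega)a$, and $K^a=\pi(\Sigma)$.

Suppose that neither of $\omega,\omega'$ is a prefix of the other, and let $u=\omega\wedge\omega'$. The transversality estimates of \cite{Falconer1988,Solomyak1998} read
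\begin{gather}
 |(U(\omega)-U(\omega'))^*\xi|\gtrsim|T_u^*\xi|,\label{eq:trans}\\
 |\{|a|\le A:|(U(\omega)-U(\omega'))a|\le\rho\}|\lesssim_A\rho^d/|\det T_u|.\label{eq:sublevel}
\end{gather}
Indeed, add the lengths of the $m$ components of $(U(\omega)-U(\omega'))^*\xi$. The two letters following $u$ contribute $2|T_u^*\xi|$, and all later letters change this by at most $2\theta(1-\theta)^{-1}|T_u^*\xi|$. This gives \eqref{eq:trans}, which implies \eqref{eq:sublevel}. We shall combine these with
\begin{equation}\label{eq:energy}
 \sum_{|u|=l}p_u^2/|\det T_u|=Z^{-l}.
\end{equation}

For an antichain $\cC$, define
\[
 \cL_{\cC}g=\sum_{w\in\cC}Z^{-|w|}g\circ f_w^{-1}.
\]
Its norm on $L^1$ is $\sum_{w\in\cC}p_w\le1$. When $\cC$ consists of all words of length $n$ we write $\cL^n$; this is the $n$th power of $\cL=\cL^1$. Let $\mathcal B$ be the class of compactly supported $g\in L^1$ such that $\|g(\cdot+z)-g\|_1\lesssim|z|^c$ for some $c>0$.

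\begin{lemma}\label{lem:mix}
\begin{enumerate}
\item For almost every $a$, the measure $\pi_\#\mu$ has a density $F\in L^2\cap\mathcal B$, and $\|\cL^ng-F\int g\|_1\to0$ for every $g\in L^1$. The convergence is exponentially fast if $g\in\mathcal B$.
\item Let $c>0$, and let $\cC_n$ be antichains of words of length at least $cn$. For almost every $a$, we have $\|\cL_{\cC_n}g\|_1\to0$ for every $g\in L^1$ with $\int g=0$.
\item Let $\mu_x$ be the conditional measures of $\mu$ given $\pi=x$, and put $\vartheta_a=\int(\mu_x\times\mu_x)F(x)^2\dd x$. If a Borel set $N\subset\Sigma^2$ is $(\mu\times\mu)$-null, then $\vartheta_a(N)=0$ for almost every $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a Fourier estimate of the kind used in \cite{PeresSchlag2000,FengFeng}. Let $\chi\ge0$ be smooth and compactly supported on $\R^{md}$. Let $g\in L^2$ have mean zero and support in a fixed ball, so that $|\hat g(\eta)|\lesssim\|g\|_2|\eta|$. Let $\cC$ be an antichain of words of length at least $n$. We have
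\[
 \widehat{\cL_{\cC}g}(\xi)=\sum_{w\in\cC}p_we^{-i\xi\cdot U(w)a}\hat g(T_w^*\xi).
\]
Expand the square and integrate against $\chi(a)\dd a\dd\xi$. The diagonal terms give $O(Z^{-n}\|g\|_2^2)$. If $w\ne w'$ and $u=w\wedge w'$, the integral in $a$ is $O((1+|T_u^*\xi|)^{-d-3})$ by \eqref{eq:trans}. Moreover, $|T_w^*\xi|$ and $|T_{w'}^*\xi|$ are at most $\min(1,2^{|u|-n})|T_u^*\xi|$. Integrating in $\xi$ and using \eqref{eq:energy}, we find $\gamma>0$ such that
\begin{equation}\label{eq:L2}
 \int\chi(a)\|\cL_{\cC}g\|_2^2\dd a\lesssim\|g\|_2^2\sum_{l\ge0}\min(1,4^{l-n})Z^{-l}\lesssim2^{-4\gamma n}\|g\|_2^2.
\end{equation}
Part (2) follows by summing over $n$, for $g$ in a countable set which is dense among the mean-zero functions in $L^1$.

For (1), fix a smooth compactly supported probability density $\phi$. A smooth $g$ supported in a given ball can be written as $\sum_{j\in\mathbb Z^d}c_j\psi e_j$, where $\psi$ is a cutoff, the $e_j$ are the characters of a large cube, and $|c_j|\lesssim(1+|j|)^{-d-1}\|g\|_{C^{d+1}}$. Put $g_j=\psi e_j-\phi\int\psi e_j$. By \eqref{eq:L2}, the sum $\sum_{n,j}2^{\gamma n}(1+|j|)^{-d-1}\|\cL^ng_j\|_2$ is finite for almost every $a$. Hence, for almost every $a$ and all smooth $g$ supported in $B(0,A)$,
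\begin{equation}\label{eq:smooth}
 \Big\|\cL^n\Big(g-\phi\int g\Big)\Big\|_2\lesssim_{a,A}2^{-\gamma n}\|g\|_{C^{d+1}}.
\end{equation}
The supports remain bounded, so the same estimate holds in $L^1$. Taking $g=\cL\phi$ shows that $\cL^n\phi$ converges exponentially fast in $L^2$. The limit $F$ is the density of the weak limit $\pi_\#\mu$. Since $\|F(\cdot+z)-F\|_1\lesssim2^{-\gamma n}+C^n|z|$ for every $n$, we have $F\in\mathcal B$. For $g\in\mathcal B$, apply \eqref{eq:smooth} to a mollification at scale $2^{-\varepsilon n}$, with $\varepsilon$ small. The statement for $g\in L^1$ follows by density.

For (3), write $F_w=Z^{-|w|}F\circ f_w^{-1}$ for the density of $\pi_\#(\mu|_{[w]})$. Then
\[
 \vartheta_a([w]\times[w'])=\int F_wF_{w'}
 =\lim_{\rho\to0}\frac{(\mu\times\mu)\{(\omega,\omega')\in[w]\times[w']:|\pi\omega-\pi\omega'|\le\rho\}}{|B(0,\rho)|}.
\]
By Fatou's lemma and \eqref{eq:sublevel}, the measure $\int\chi(a)\vartheta_a\dd a$ is bounded on cylinders by a multiple of $|\det T_{\omega\wedge\omega'}|^{-1}\dd\mu\dd\mu$. The latter measure is finite by \eqref{eq:energy}, so the bound extends to Borel sets.
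\end{proof}

We shall use (2) and (3) for countably many sequences $\cC_n$ and sets $N$, none of which depends on $a$. Call $a$ \emph{typical} if (1) and all these instances hold.

\section{An independence property of the overlaps}\label{sec:ind}
Say that words $v_1,\dots,v_k$ of equal length are \emph{independent} if the linear maps
\[
 \R^{md}\to\R^{(k-1)d},\qquad b\mapsto\big((U(w_l)-U(w_1))b\big)_{l=2}^k,
\]
have uniformly bounded right inverses as $w_l$ ranges over the finite words beginning with $v_l$. This property does not involve $a$. For the rest of the paper, put
\begin{equation}\label{eq:k}
 k=2\quad\text{if }d=1,\qquad k=H-d+2\quad\text{if }d\ge2.
\end{equation}

\begin{proposition}\label{prop:ind}
Let $a$ be typical and let $\Omega=\{F>0\}$. There are independent words $v_1,\dots,v_k$ such that $\bigcap_lf_{v_l}(\Omega)$ has positive measure.
\end{proposition}

Since $F=\cL F$, we have $\Omega=\bigcup_if_i(\Omega)$ up to a null set. As $Z>1$, two of the sets $f_i(\Omega)$ overlap in positive measure. By \eqref{eq:trans}, this settles the case $d=1$. In the remainder of the section, $d\ge2$ and $a$ is a fixed typical parameter.

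\subsection*{Fibres and relations}
Lemma~\ref{lem:mix}(1), applied to $\one_D$, shows that
\begin{equation}\label{eq:ergodic}
 \Big|\Omega\setminus\bigcup_uf_u(D)\Big|=0\qquad\text{whenever }|D|>0.
\end{equation}
Delete from $\Omega$ a suitable Borel null set which is invariant under the countable group generated by the $f_i$. We may then assume that $\Omega=\bigcup_if_i(\Omega)$ exactly, and that each non-empty finite intersection $D$ of sets $f_w(\Omega)$ has positive measure and satisfies $\Omega=\bigcup_uf_u(D)$. For $x\in\Omega$, put
\[
 X_x=\{\omega\in\Sigma:x\in f_{\omega|n}(\Omega)\text{ for all }n\}.
\]
These sets are non-empty and compact, and $uX_y\subset X_{f_u(y)}$. Also, $\omega\in X_{\pi\omega}$ for $\mu$-almost every $\omega$. A \emph{relation} is a linear map $U(\omega)-U(\omega')$ with $\omega,\omega'$ in a common $X_x$.

Every relation can be copied near every point of every fibre. Precisely, let $\omega\in X_x$ and let $R$ be a relation. Then there are $\sigma,\sigma'\in X_x$ arbitrarily close to $\omega$ such that
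\begin{equation}\label{eq:split}
 U(\sigma)-U(\sigma')=T_uR'
\end{equation}
for some word $u$ and some $R'$ arbitrarily close to $R$. To see this, write $R=U(\tau)-U(\tau')$, take $n$ large and let $D=f_{\tau|n}(\Omega)\cap f_{\tau'|n}(\Omega)$. We can write $f_{\omega|n}^{-1}(x)=f_z(y)$ with $y\in D$. The set $X_y$ meets both $[\tau|n]$ and $[\tau'|n]$, so $u=(\omega|n)z$ works. We call this \emph{splitting $\omega$ by $R$}.

Fix a composition series of $\R^d$ for the group $\Gamma$ generated by the $T_i$. Let $E$ be one of its factors, and put $e=\dim E$. Thus $\Gamma$ acts irreducibly on $E$, and each $T_i$ has norm at most $\theta$ for the induced Euclidean structure. Formula \eqref{eq:U} induces maps $E^m\to E$, denoted by the same symbols.

\begin{lemma}\label{lem:span}
Let $W\subset E^m$ be a subspace with $\dim W\ge e+H$. For almost every $x\in\Omega$, the space
\[
 S(x)=\operatorname{span}\{(U(\omega)-U(\omega'))b:\omega,\omega'\in X_x,\ b\in W\}
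\]
is equal to $E$.
\end{lemma}

\begin{proof}
The field $S$ is measurable, and $T_uS(y)\subset S(f_u(y))$. Applying \eqref{eq:ergodic} to the set on which $\dim S$ equals its essential supremum $q$, we see that $\dim S=q$ almost everywhere. Hence $T_uS(y)=S(f_u(y))$ almost everywhere. We show first that $S$ is constant, so that $q\in\{0,e\}$ by irreducibility, and then that $q\ne0$.

\emph{The field is constant.} We use Furstenberg's martingale argument \cite{Furstenberg1963}. Let $\mathbb V$ be an irreducible representation of $\Gamma$, and let $\ell\colon\Sigma\to\mathbb P(\mathbb V)$ be measurable with $\ell(i\omega)=T_i\ell(\omega)$ almost surely. Its law $\lambda$ satisfies $\lambda=\sum p_iT_i\lambda$. The conditional law of $\ell$ given $\omega|n$ is $T_{\omega|n}\lambda$, so
\begin{equation}\label{eq:mart}
 T_{\omega|n}\lambda\to\delta_{\ell(\omega)}\qquad\text{almost surely.}
\end{equation}
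The smallest subspace carrying $\lambda$ is invariant, and hence equals $\mathbb V$. If $M$ is a limit point of $T_{\omega|n}/\|T_{\omega|n}\|$ in $\operatorname{End}\mathbb V$, then \eqref{eq:mart} shows that $M$ maps $\lambda$-almost every line into $\ell(\omega)$. Therefore $\ell(\omega)=M\mathbb V$. In particular, $\mathbb V$ admits at most one such map $\ell$, up to null sets.

If $\lambda$ has atoms, those of maximal mass are permuted by $\Gamma$. They are then atoms of the same mass for every $T_{\omega|n}\lambda$, and \eqref{eq:mart} forces $\ell$ to be constant. So if $\dim\mathbb V>1$, the set $N_{\mathbb V}=\{(\omega,\omega'):\ell(\omega)=\ell(\omega')\}$ is $(\mu\times\mu)$-null. It depends only on $\mathbb V$, and Lemma~\ref{lem:mix}(3) gives $\vartheta_a(N_{\mathbb V})=0$ for typical $a$. Consequently $\ell$ is not almost surely a function of $\pi\omega$.

Now assume $q\ge1$. By a theorem of Chevalley \cite[p.~88]{Chevalley1955}, tensor products of finite-dimensional semisimple representations of a group are semisimple in characteristic zero. Fix a decomposition of $\bigwedge^qE$ into irreducible summands, independently of $a$. The projection of the line $\bigwedge^qS(x)$ to a given summand is either zero almost everywhere or non-zero almost everywhere, by \eqref{eq:ergodic}. The previous paragraph shows that it is zero for the summands of dimension greater than $1$. The ratio $\varrho(\omega)$ of two non-vanishing coordinates of $\bigwedge^qS(\pi\omega)$ in one-dimensional summands satisfies $\varrho(i\omega)=c_i\varrho(\omega)$, with $c_i\ne0$. As in \eqref{eq:mart}, dilates of the law of $\varrho$ converge to a point mass in $\R\setminus\{0\}$. The law of the quotient of two independent copies of $\varrho$ is unaffected by dilation, so it is $\delta_1$. Thus $\varrho$ is constant, and so is $S$.

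\emph{The field is not zero.} Suppose that $q=0$. If $U(\omega)b=c$ for all $\omega\in\Sigma$, then $b_i=c-T_ic$. Such vectors $b$ form a space $W_0$ of dimension at most $e$. Replace $W$ by a complement of $W\cap W_0$ in $W$, and put $s=\dim W\ge H$. For $\eta\in E$, let $Y_\eta(\omega)\in W^*\cong\R^s$ be the functional $b\mapsto\eta\cdot U(\omega)b$. Then
\[
 Y_\eta(w\tau)=Y_\eta(w)+Y_{T_w^*\eta}(\tau),
\]
and $Y_\eta$ is almost surely a function of $\pi$, because $q=0$.

For $0\ne b\in W$, the vectors $U(\tau)b-U(\tau')b$ with $\tau,\tau'\in\Sigma$ span a non-zero invariant subspace, namely $E$. Hence, for $\eta\ne0$, the differences $Y_\eta(\tau)-Y_\eta(\tau')$ span $W^*$. Applying this to $T_w^*\eta$ for long words $w$, we obtain spanning sets of arbitrarily short differences. It follows that
\begin{equation}\label{eq:dense}
 \text{the vectors $Y_\eta(\tau)-Y_\eta(\tau')$ generate a dense subgroup of $W^*$.}
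\end{equation}

Fix a unit vector $\xi\in E$, independently of $a$, and let $\Lambda_n$ be the law of $2^nY_\xi$. Let $\|\cdot\|_*$ be the norm dual to the $1$-Lipschitz functions bounded by $1$. We claim that
\begin{equation}\label{eq:invariance}
 \|\Lambda_n*\delta_z-\Lambda_n\|_*\to0\qquad\text{for every }z\in W^*.
\end{equation}
Let $\cC_n$ consist of the words which are minimal, in the prefix order, subject to $|T_w^*\xi|\le2^{-n}$. Their cylinders partition $\Sigma$, their lengths are $\gtrsim n$, and the vectors $2^nT_w^*\xi$ lie in a fixed compact set $\mathcal A\subset E\setminus\{0\}$. For a half-open dyadic cube $I\subset E$ meeting $\mathcal A$, pick $\eta_I\in I\cap\mathcal A$ and put
\[
 \cC_{n,I}=\{w\in\cC_n:2^nT_w^*\xi\in I\},\qquad
 \lambda_{n,I}=\sum_{w\in\cC_{n,I}}p_w\delta_{2^nY_\xi(w)}.
\]
For a word $v$, let $\Lambda_{n,I}^v$ be the image of $\sum_{w\in\cC_{n,I}}p_w\,\mu(\,\cdot\mid[wv])$ under $2^nY_\xi$. We omit $v$ when it is empty. The image of the same measure under $\pi$ has density $\cL_{\cC_{n,I}}(F_v/p_v)$. Since $Y_\xi$ is a function of $\pi$, Lemma~\ref{lem:mix}(2) shows that $\Lambda_{n,I}^v-\Lambda_{n,I}\to0$ in total variation. Taking for $v$ longer and longer prefixes of a given $\tau\in\Sigma$, we deduce that, as $n\to\infty$,
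\[
 \|\Lambda_{n,I}-\lambda_{n,I}*\delta_{Y_{\eta_I}(\tau)}\|_*\le C\operatorname{diam}(I)\,\lambda_{n,I}(W^*)+o(1).
\]
So translation by $Y_{\eta_I}(\tau)-Y_{\eta_I}(\tau')$ changes $\Lambda_{n,I}$ by at most twice this amount. Given $z$ and $\varepsilon>0$, \eqref{eq:dense} and compactness provide $N$ such that, for every $\eta\in\mathcal A$, the vector $z$ is within $\varepsilon$ of a sum of at most $N$ differences $Y_\eta(\tau)-Y_\eta(\tau')$. Use a dyadic partition with $\operatorname{diam}I\le\varepsilon/N$, apply the triangle inequality, and sum over the finitely many cubes $I$. Since $\sum_I\Lambda_{n,I}=\Lambda_n$, the upper limit in \eqref{eq:invariance} is $O(\varepsilon)$. This proves the claim.

We finish by averaging over scales, in the spirit of \cite{HochmanShmerkin2012}. Let $\phi(y)=ce^{-|y|}$ be a probability density on $W^*$, and put $\tilde\phi(y)=2^s\phi(2y)$. The functions $\psi_n=(\Lambda_n*\tilde\phi)/(\Lambda_n*\phi)$ are bounded by $2^s$. Their logarithms are uniformly Lipschitz, and hence so are they. By \eqref{eq:invariance} and dominated convergence,
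\[
 \int\psi_n\dd\Lambda_n=\int\psi_n\cdot(\Lambda_n*\phi)\dd y+o(1)=1+o(1).
\]
Put $D_n(\omega)=2^{ns}(\Lambda_n*\phi)(2^nY_\xi(\omega))$. Then $D_{n+1}/D_n=\psi_n(2^nY_\xi)$, so Jensen's inequality gives $\int\log D_n\dd\mu\le o(n)$. On the other hand, if $l$ is the least integer with $\theta^l\le2^{-n}$, then $2^nY_\xi$ varies by $O(1)$ on cylinders of length $l$. Therefore $D_n(\omega)\gtrsim2^{ns}p_{\omega|l}$, and $\int\log D_n\dd\mu\ge ns-hl-O(1)$. We conclude that $s\le h/\log(1/\theta)<H$, a contradiction.
\end{proof}

The lemma says that many relations together fill $E$. We need a single one to do so.

\begin{lemma}\label{lem:rank}
For $1\le q\le e$, put $s_q=e+H+q(q-1)/2$. If $W\subset E^m$ and $\dim W\ge s_q$, then some relation has rank at least $q$ on $W$.
\end{lemma}

\begin{proof}
The case $q=1$ follows from Lemma~\ref{lem:span}. Assume the statement for some $q<e$. Suppose that $\dim W\ge s_{q+1}=s_q+q$, but that all relations have rank at most $q$ on $W$. Choose a relation $R_1$ of rank $q$ on $W$, and a relation $R_2$ of rank $q$ on $W\cap\ker R_1$. The pair $(R_1,R_2)\colon W\to E^2$ has rank $2q$.

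Choose $x\in\Omega$ such that $S(y)=E$ whenever $y=f_u^{-1}(x)\in\Omega$. Split a point of $X_x$ by $R_1$, and then split the second of the resulting points by $R_2$. By \eqref{eq:split} and lower semicontinuity of the rank, we obtain $\omega^1,\omega^2,\omega^3\in X_x$ for which the pair
\[
 A=U(\omega^1)-U(\omega^2),\qquad B=U(\omega^2)-U(\omega^3)
\]
has rank at least $2q$ on $W$. This remains true throughout a product neighbourhood of the triple in $X_x^3$. On that neighbourhood $(A,B)W=AW\times BW$, so $(A+B)W=AW+BW$. As $A+B$ is also a relation, we must have
\[
 AW=BW=(A+B)W.
\]
This $q$-dimensional space is determined by any two of the three points. Moving one point at a time, we see that it equals a fixed space $G$ on the whole neighbourhood. Hence, for large $n$ and $u=\omega^1|n$, we have $(U(\sigma)-U(\sigma'))W\subset G$ for all $\sigma,\sigma'\in X_x\cap[u]$. This gives $T_uS(f_u^{-1}(x))\subset G\ne E$, contrary to the choice of $x$.
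\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ind}]
Suppose that for each composition factor $E$ we are given $W_E\subset E^m$ with $\dim W_E\ge(H+1)e$. We claim that one relation maps every $W_E$ onto $E$. Note that, by \eqref{eq:count},
\[
 (H+1)e-(s_e+e-1)=(e-1)(H-1-e/2)\ge0.
\]
Treat the factors in turn. Among the relations which are onto for the factors already treated, take $R=U(\omega)-U(\omega')$ with maximal rank $q$ on the next space $W_E$. If $q<e$, then $W_E\cap\ker R$ has dimension at least $s_e$, and Lemma~\ref{lem:rank} gives a relation $R_2$ mapping it onto $E$. Split $\omega'$ by $R_2$ into $\sigma,\sigma'$, and put $A=U(\omega)-U(\sigma)$ and $B=U(\sigma)-U(\sigma')$. The relations $A$ and $A+B$ are close to $R$, so they are onto for the earlier factors. Hence both have rank at most $q$ on $W_E$. But $(A,B)$ has rank at least $q+e$ on $W_E$. So $B$, and with it $A+B$, maps $W_E\cap\ker A$ onto $E$. This contradiction proves the claim.

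Fix $x\in\Omega$. We construct $\omega^1,\dots,\omega^l\in X_x$ whose consecutive differences $U(\omega^j)-U(\omega^{j+1})$ jointly map $E^m$ onto $E^{l-1}$, for every factor $E$. For $l=1$ there is nothing to prove. If this has been done for some $l<k$, then by \eqref{eq:count} and \eqref{eq:k} the common kernel $W_E$ has dimension
\[
 (m-l+1)e\ge(m-H+d)e\ge(H+1)e.
\]
Splitting $\omega^l$ by a relation provided by the claim gives $l+1$ points with the same property.

A map which preserves filtrations and is onto on each factor is onto. Hence the $k-1$ consecutive differences jointly map $\R^{md}$ onto $\R^{(k-1)d}$. Sufficiently long prefixes $v_l$ of the $\omega^l$ are therefore independent. The set $\bigcap_lf_{v_l}(\Omega)$ contains $x$, so it has positive measure.
\end{proof}

\section{An amplification step}\label{sec:amp}
Put $\varepsilon=\frac14\log Z$ and
\[
 \cW_n=\{w:|w|=n,\ |\log p_w+hn|\le\varepsilon n\},\qquad\beta=h-d+1-2\varepsilon>1.
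\]
The words of length $n$ outside $\cW_n$ have exponentially small total weight, by Hoeffding's inequality. For $w\in\cW_n$,
\begin{equation}\label{eq:inverse}
 \|T_w^{-1}\|\le\frac{\|T_w\|^{d-1}}{p_wZ^n}\le2^{(\beta-\varepsilon)n}.
\end{equation}
Set $\alpha=1$ if $d\ge2$, and $\alpha=h-\varepsilon$ if $d=1$. In both cases \eqref{eq:k} gives
\begin{equation}\label{eq:race}
 1+\beta/\alpha<k.
\end{equation}

\subsection*{A coincidence estimate}
Let $v_1,\dots,v_k$ be independent, and let $A$ and $L\le j$ be positive integers. Let $\mathcal V_l$ be the set of words
\[
 v_lw_0\,v_{l_1}w_1\cdots v_{l_j}w_j,\qquad w_i\in\cW_n,\quad1\le l_i\le k.
\]
Let $\rho$ be the largest power of $2$ not exceeding $2^{-\alpha Ln}$, put $C_0=4\sqrt{md}$, and define
\[
 \Phi_n(a)=\rho^{-(k-1)d}\sup_{|y_1|,\dots,|y_k|\le A}\ \sum p_{w^1}\cdots p_{w^k}.
\]
Here the sum runs over the tuples $w^l\in\mathcal V_l$ with $|f_{w^l}(y_l)-f_{w^1}(y_1)|\le C_0\rho$ for all $l$.

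\begin{lemma}\label{lem:Phi}
For almost every $a_0$ the following holds, for all choices of $v_l,A,L,j$ and every positive integer $M$. The average of $\Phi_n$ over the cube $\mathbf Q_n$ with centre $a_0$ and side length $2^{-Mn}$ is $O(n^{2m+2})$.
\end{lemma}

\begin{proof}
There are countably many choices. By Fubini's theorem and the Borel--Cantelli lemma, it suffices to show that the integral of $\Phi_n$ over any fixed ball is $O(n^{2m})$.

If $d\ge2$, then $\|T_{w^l}\|\lesssim\rho$, so the condition in the sum implies $|(U(w^l)-U(w^1))a|\lesssim\rho$ for all $l$. By independence, this holds for a set of parameters of measure $O(\rho^{(k-1)d})$.

If $d=1$, let $\lambda=\sum_{w\in\mathcal V_1\cup\mathcal V_2}p_w\delta_{U(w)a}$. The numbers $T_w$ take $O(n^m)$ values. Separating these values and using the Cauchy--Schwarz inequality, we get
\begin{align*}
 \rho\,\Phi_n(a)&\lesssim n^{2m}\sup_c(\lambda\times\lambda)\{|z-z'-c|\le C_0\rho\}\\
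 &\lesssim n^{2m}(\lambda\times\lambda)\{|z-z'|\le\rho\}.
\end{align*}
The pairs $w=w'$ contribute at most $\max p_w\lesssim\rho$ to the last measure, by the choice of $\alpha$. After integration in $a$, the other pairs contribute $O(\rho)$ by \eqref{eq:sublevel} and \eqref{eq:energy}.
\end{proof}

\subsection*{The random walk}
Fix a typical $a_0$ which also satisfies Lemma~\ref{lem:Phi}, and words $v_l$ given by Proposition~\ref{prop:ind}. Constants may now depend on these choices, and $n$ is large. At the parameter $a_0$, the function $G=\min_lF\circ f_{v_l}^{-1}$ belongs to $\mathcal B$ and is positive on a set of positive measure. Choose $c_*>0$ so that $g=\min(1,(G-c_*)_+)\in\mathcal B$ has positive integral, and put $\kappa=\frac{c_*}4\int g$. Let $g_n$ be a non-negative mollification of $g$ at scale $2^{-n}$. The functions $g,g_n$ are kept fixed when $a$ varies. For an arbitrary parameter $a$, define
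\[
 Q_l\varphi=Z^{-n}\sum_{w\in\cW_n}(g_n\varphi)\circ f_{v_lw}^{-1},\qquad
 P_l\varphi=\frac{Q_l\varphi}{\max(Q_l1,\kappa)},\qquad P=\frac1k\sum_{l=1}^kP_l.
\]
These operators are positive and satisfy $P_l1\le1$. Their norms on $L^1$ are bounded uniformly in $n$ and $a$. Put
\[
 \Psi_0=\min\Big(1,\big(2-\kappa^{-1}\min_lQ_l1\big)_+\Big),\qquad\Psi_t=P^t\Psi_0.
\]
Thus $0\le\Psi_t\le1$, and
\begin{equation}\label{eq:alive}
 \Psi_0(x)<1\quad\Longrightarrow\quad P1(x)=1.
\end{equation}
For $a$ near $a_0$ there is a fixed ball $B(0,A)$ outside which $\Psi_0=1$ and $\Psi_t=0$ for $t\ge1$.

At $a=a_0$, Lemma~\ref{lem:mix}(1) shows that $Q_l1=(\cL_{\cW_n}g_n)\circ f_{v_l}^{-1}$ converges exponentially fast in $L^1$ to $(\int g)F\circ f_{v_l}^{-1}$. This limit is at least $4\kappa$ on $\{g>0\}$. Hence $\Psi_0$ vanishes on $\{g>0\}$ outside a set of exponentially small measure, and $\int g_n\Psi_0$ is exponentially small.

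Next, $\Psi_{t+1}$ is a combination of the functions $\Psi_t\circ f_{v_lw}^{-1}$. The coefficients are non-negative with sum at most $1$, and the sum of their Lipschitz constants in $(x,a)$ is at most $2^{Cn}$. Likewise $\operatorname{Lip}\Psi_0\le2^{Cn}$. By \eqref{eq:inverse}, $\operatorname{Lip}\Psi_{t+1}\le\frac122^{\beta n}\operatorname{Lip}\Psi_t+2^{Cn}$. Consequently there are an integer $M$ and a number $\gamma>0$ such that
\begin{gather}
 \operatorname{Lip}_{(x,a)}\Psi_t\le2^{(\beta t+M)n}\qquad(t\ge0),\label{eq:lip}\\
 \int\Psi_1\dd x\lesssim\int g_n\Psi_0\dd x\lesssim2^{-\gamma n}\qquad(a\in\mathbf Q_n),\label{eq:start}
\end{gather}
where $\mathbf Q_n$ has centre $a_0$ and side length $2^{-Mn}$.

\subsection*{Raising the measure to the power $k$}
Fix a positive integer $r$, to be chosen independently of $n$, and put $\delta=(1-1/k)^r$. For an integer $t\ge1$ and $c,\tau>0$, let $\mathcal S(t,c,\tau)$ be the assertion that
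\[
 |\{x:\Psi_t(x)>c\}|\le2^{-\tau n}
\]
for all $a\in\mathbf Q_n$ outside a set of measure $o(|\mathbf Q_n|)$, as $n\to\infty$.

\begin{lemma}\label{lem:step}
Let $L=\lceil(\beta t+M+1)/\alpha\rceil$. Then $\mathcal S(t,c,\tau)$ implies $\mathcal S(t+L+r,\,c+4\delta,\,\tau')$ for every $\tau'<k\tau$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $t$ and $r$. Divide $\mathbf Q_n$ into cubes $\mathbf q$ of side length $\rho$, with $\rho\asymp2^{-\alpha Ln}$ as above. Retain those which contain a parameter at which the set $\{\Psi_t>c\}$ has measure at most $2^{-\tau n}$, and denote this set by $B=B_{\mathbf q}\subset B(0,A)$. The discarded cubes have total measure $o(|\mathbf Q_n|)$. By \eqref{eq:lip}, $\Psi_t\le c+\delta+\one_B$ for every $a\in\mathbf q$. With $z_j=P^j\one_B$, it follows that
\begin{equation}\label{eq:freeze}
 \Psi_{t+L+r}\le c+\delta+z_{L+r}\qquad(a\in\mathbf q).
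\end{equation}

Let $L\le j<L+r$. Since $g_n\le1$, we have $P_lz_j\lesssim\cL_{\mathcal V_l}\one_B$. Fix words $w^l\in\mathcal V_l$. By independence, the image of Lebesgue measure on $\R^d\times\mathbf q$ under
\[
 (x,a)\mapsto(x_l)_{l=1}^k=(x-U(w^l)a)_{l=1}^k
\]
has density $O(|\mathbf q|\rho^{-(k-1)d})$. On its support, each point $x_l+U(w^l)a'$ is within $C_0\rho$ of $x_1+U(w^1)a'$, for every $a'\in\mathbf q$. Substitute $x_l=T_{w^l}y_l$ and recall that $Z^{-|w|}|\det T_w|=p_w$. Summing over the words, we obtain
\[
 \int_{\mathbf q}\int\prod_{l=1}^kP_lz_j\dd x\dd a\lesssim|B|^k|\mathbf q|\inf_{\mathbf q}\Phi_n\le2^{-k\tau n}\int_{\mathbf q}\Phi_n.
\]
Let $A_j=\{x:\min_lP_lz_j(x)>\delta\}$. Summing over the retained cubes and applying Lemma~\ref{lem:Phi}, we get
\begin{equation}\label{eq:broad}
 \sum_{\mathbf q}\int_{\mathbf q}|A_j|\dd a\lesssim n^{2m+2}2^{-k\tau n}|\mathbf Q_n|.
\end{equation}

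Outside $A_j$, one of the $k$ branches is negligible. This is a simple instance of the broad--narrow alternative of Bourgain and Guth \cite{BourgainGuth2011}. If $z_j\le b+\varphi$, with a constant $b\ge0$ and a function $\varphi\ge0$, then
\[
 z_{j+1}\le\frac\delta k+\Big(1-\frac1k\Big)b+P\varphi+\one_{A_j}.
\]
Starting from $z_L\le1$ and applying this $r$ times gives
\[
 z_{L+r}\le\delta+(1-1/k)^r+\varphi=2\delta+\varphi,\qquad
 \varphi=\sum_{j=L}^{L+r-1}P^{L+r-1-j}\one_{A_j}.
\]
By \eqref{eq:freeze}, the set $\{\Psi_{t+L+r}>c+4\delta\}$ is contained in $\{\varphi>\delta\}$, so its measure is $O(\sum_j|A_j|)$. The conclusion follows from \eqref{eq:broad} and Markov's inequality.
\end{proof}

\section{Iteration and proof of Theorem~\ref{thm:main}}
Let $\mathcal O$ be the set of parameters for which \eqref{eq:cover} holds for some non-empty compact $C$ and some $\cW$. We have already observed that $\mathcal O$ is open, and that $K^a$ has interior points for $a\in\mathcal O$. We shall prove that, for every $a_0$ as in Section~\ref{sec:amp},
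\begin{equation}\label{eq:density}
 |\mathbf Q_n\setminus\mathcal O|=o(|\mathbf Q_n|).
\end{equation}

\subsection*{A uniform bound}
By \eqref{eq:start}, $\mathcal S(1,\delta,\tau)$ holds for every $\tau<\gamma$. Put $t_0=1$ and
\[
 t_{i+1}=t_i+\lceil(\beta t_i+M+1)/\alpha\rceil+r.
\]
By Lemma~\ref{lem:step}, $\mathcal S(t_i,(4i+1)\delta,\tau)$ holds for every $\tau<k^i\gamma$. Moreover, $t_i\le C_1r(1+\beta/\alpha)^i$, where $C_1$, like $M$ and $\gamma$, does not depend on $r$. By \eqref{eq:race}, there is a least $i$ such that
\[
 k^i\gamma>d(\beta t_i+M).
\]
For this $i$ we have $i=O(\log r)$ and $t_i\le r^{O(1)}$ as $r\to\infty$. Since $\delta$ decays exponentially in $r$, we can now fix $r$ so that, with $J=t_i$,
\[
 (4i+2)\delta<\frac1{8J}.
\]
If $\Psi_J(x)>(4i+2)\delta$ at some point, then \eqref{eq:lip} shows that $\{\Psi_J>(4i+1)\delta\}$ contains a ball of radius $\delta2^{-(\beta J+M)n}$. This is incompatible with the bound $2^{-\tau n}$ on its measure when $d(\beta J+M)<\tau<k^i\gamma$ and $n$ is large. Hence
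\begin{equation}\label{eq:sup}
 \sup_x\Psi_J(x)<\frac1{8J}
\end{equation}
for all $a\in\mathbf Q_n$ outside a set of measure $o(|\mathbf Q_n|)$.

\subsection*{The recurrent set}
Take $n$ large and $a\in\mathbf Q_n$ satisfying \eqref{eq:sup}. Define
\[
 V=\sum_{t=0}^{J-1}\Big(1+\frac tJ\Big)\Psi_t,\qquad C=\{x:V(x)\le1/2\}.
\]
The function $V$ is continuous, and $V\ge\Psi_0=1$ outside a ball, so $C$ is compact. By \eqref{eq:start} and the $L^1$ bound for $P$, we have $\int g_nV\lesssim2^{-\gamma n}$, whereas $\int g_n=\int g>0$. Thus $C$ is non-empty. Since $P\Psi_t=\Psi_{t+1}$,
\[
 PV\le V-\frac1J\sum_{t=0}^{J-1}\Psi_t+2\Psi_J\le\Big(1-\frac1{2J}\Big)V+2\Psi_J.
\]
Let $x\in C$. Then \eqref{eq:sup} gives $PV(x)<1/2$. Also $\Psi_0(x)\le1/2$, so by \eqref{eq:alive} the number $PV(x)$ is a convex combination of the values $V(f_{v_lw}^{-1}(x))$, $w\in\cW_n$. One of these values is less than $1/2$, and the corresponding point lies in $\operatorname{int}C$. This is \eqref{eq:cover} with $\cW=\{v_lw:1\le l\le k,\ w\in\cW_n\}$, and \eqref{eq:density} follows.

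Since \eqref{eq:density} holds for almost every $a_0$, the Lebesgue density theorem shows that the complement of $\mathcal O$ is null. This proves Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}
\bibitem{ARW2026} A.~Algom, F.~Rodriguez Hertz and Z.~Wang, \emph{Smooth projections of self-similar measures}, arXiv:2607.15635.
\bibitem{BourgainGuth2011} J.~Bourgain and L.~Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.
\bibitem{Chevalley1955} C.~Chevalley, \emph{Th\'eorie des groupes de Lie, tome III}, Hermann, Paris, 1955.
\bibitem{CJPPS2006} M.~Cs\"ornyei, T.~Jordan, M.~Pollicott, D.~Preiss and B.~Solomyak, \emph{Positive-measure self-similar sets without interior}, Ergodic Theory Dynam. Systems \textbf{26} (2006), 755--758.
\bibitem{ErdosRenyi1965} P.~Erd\H{o}s and A.~R\'enyi, \emph{Probabilistic methods in group theory}, J. Analyse Math. \textbf{14} (1965), 127--138.
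\bibitem{Falconer1988} K.~J. Falconer, \emph{The Hausdorff dimension of self-affine fractals}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988), 339--350.
\bibitem{FengFeng} D.-J. Feng and Z.~Feng, \emph{Typical self-affine sets with non-empty interior}, arXiv:2209.09126.
\bibitem{Furstenberg1963} H.~Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. \textbf{108} (1963), 377--428.
\bibitem{HochmanShmerkin2012} M.~Hochman and P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. (2) \textbf{175} (2012), 1001--1059.
\bibitem{JinSahlsten2026} X.~Jin and T.~Sahlsten, \emph{Absolute continuity of projections and dimension conservation for self-similar sets and measures}, arXiv:2609.29301.
\bibitem{JPS2007} T.~Jordan, M.~Pollicott and K.~Simon, \emph{Hausdorff dimension for randomly perturbed self affine attractors}, Comm. Math. Phys. \textbf{270} (2007), 519--544.
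\bibitem{Mattila2015} P.~Mattila, \emph{Fourier analysis and Hausdorff dimension}, Cambridge University Press, 2015.
\bibitem{MoreiraYoccoz2001} C.~G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. (2) \textbf{154} (2001), 45--96.
\bibitem{Orponen2025} T.~Orponen, \emph{A note on higher integrability of projections}, arXiv:2509.06474.
\bibitem{PeresSchlag2000} Y.~Peres and W.~Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. \textbf{102} (2000), 193--251.
\bibitem{Shmerkin2019} P.~Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. (2) \textbf{189} (2019), 319--391.
\bibitem{Solomyak1998} B.~Solomyak, \emph{Measure and dimension for some fractal families}, Math. Proc. Cambridge Philos. Soc. \textbf{124} (1998), 531--546.
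\bibitem{Takahashi} Y.~Takahashi, \emph{Sums of two homogeneous Cantor sets}, arXiv:1710.10066.
\bibitem{Vergara2026} V.~Vergara, \emph{Failure of endpoint integrability for orthogonal projections of Frostman measures}, arXiv:2611.39102.
\end{thebibliography}
\end{document}
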